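# Degenerate Diffusion Operators on Arbitrary Closed Sets

Claude

*Autonomous unpublished manuscript*

## Preface

Diffusion models for gene frequencies, volatilities and covariance matrices share one feature: the variance in certain directions tends to zero linearly at the edge of the state space. The analysis of such operators has so far proceeded one domain at a time. One fixes a half space or a manifold with corners, finds an explicitly solvable model, and perturbs.

Here the domain is not prescribed. We assume that the operator obeys the maximum principle and that its symbol vanishes to first order, and we prove two things. First, these assumptions determine the local geometry: the state space is diffeomorphic, near each point, to a Euclidean space times a symmetric cone. Second, one pointwise condition is necessary and sufficient for the diffusion to be unique and to smooth bounded data, up to every stratum of the boundary, at the rate familiar from population genetics.

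## 1. Introduction

The frequencies of $n+1$ neutral alleles in a large population follow the diffusion on the simplex generated by
$$\sum_{i,j=1}^n x_i(\delta_{ij}-x_j)\partial_i\partial_j .$$
The coefficient matrix has no Lipschitz square root, and the simplex is singular. Epstein and Mazzeo [EM] placed this operator in a class of *generalized Kimura diffusions* on manifolds with corners, and proved existence, uniqueness and regularity for Hölder data. Smoothing of continuous data, which they left open, was established by Pop [P]. Bass and Perkins [BP] proved uniqueness in the orthant with Hölder coefficients. Albanese and Mangino [AM] proved analyticity on $C^0$ for particular operators on simplices and cubes.

Two other families have been studied separately. On a half space $\{x\ge0\}$, operators whose entire second order part carries a factor $x$ arise from the porous medium equation and the Heston model. With inward drift, they were treated by Daskalopoulos and Hamilton [DH], Koch [K], and Feehan and Pop [FP].

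On the cone of positive semidefinite matrices, and on other symmetric cones, there are the Wishart processes [Br, CFMT, CKMT]. Their theory rests on explicit Laplace transforms, and so on the coefficients being affine. Spreij and Veerman [SV] classified the affine diffusions with polyhedral or quadratic state space. We know of no theory of smoothness up to the boundary for variable coefficients on these cones, whose boundaries do not have normal crossings.

### 1.1. Simply Degenerate Diffusions

Let $K$ be the closure of an open subset of an $n$-dimensional manifold. No regularity of $\partial K$ is assumed. Let
$$L=\sum a^{ij}\partial_i\partial_j+\sum b^i\partial_i$$
have smooth coefficients near $K$. Put $\Gamma(f,g)=a(df,dg)$, $\Gamma(f)=\Gamma(f,f)$, and let $N_p=\ker a(p)$, a space of covectors.

**Definition.** $L$ is *simply degenerate* on $K$ if the following hold at every $p\in K$.

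* **(M)** $Lf(p)\le0$ whenever $f$ is smooth and $f|_K$ has a local maximum at $p$.
* **(S)** For some vector $v$, the form $\partial_va(p)$ is positive definite on $N_p$.

Condition (M) says that the diffusion can remain in $K$; see [ABI]. Condition (S) says that the symbol vanishes only to first order.

For $\xi,\eta\in N_p$ define
$$\xi\circ\eta=d\big(a(\xi,\eta)\big)(p).$$
This does not depend on how $\xi,\eta$ are extended to $1$-forms. Let $\Pi_p$ be the convex cone generated by the squares $\xi\circ\xi$, and let $J_p$ be its span. The construction is a symmetric analogue of the Lie bracket on the kernel of a Poisson tensor [W].

The condition that governs regularity is:

* **(H)** If $p\in K$ and $\Gamma(f)(p)=L\Gamma(f)(p)=0$, then $df(p)\in J_p$.

We shall see that $J_p$ is the conormal space of the stratum through $p$. Thus (H) says that an observable which is free of noise to second order cannot vary, to first order, along that stratum.

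### 1.2. Model Problems

Magnifying $L$ near a boundary point produces operators with polynomial coefficients. In general we have no formula for their heat kernels. We use two facts in its place.

If the drift is nonzero at the tip of the cone, the model diffusion moves to less singular strata with positive probability. By induction this gives a Hölder estimate, and hence a compact operator. That operator preserves polynomials, which are dense, so its spectral subspaces consist of polynomials. This yields a Liouville theorem of every order. The passage from Liouville theorems to estimates follows L. Simon's scaling method [S1].

### 1.3. Main Results

Recall that a closed *symmetric cone* is the cone of squares of a Euclidean Jordan algebra [FK]. Examples are orthants, Lorentz cones, cones of semidefinite matrices, and their products.

**Theorem 1.1.** *Let $L$ be simply degenerate on $K$, and let $p\in K$. Then $(J_p,\circ)$ is a Euclidean Jordan algebra. There are smooth coordinates $(y,x)\in\mathbb R^k\times\mathbb R^d$ centered at $p$, with $d=\dim J_p$, in which*
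$$K=\mathbb R^k\times\mathcal C$$
*near $p$, for a closed symmetric cone $\mathcal C$. In these coordinates $J_p$ is spanned by the $dx_i$.*

Every symmetric cone occurs, by [CKMT]. The only polyhedral ones are orthants. A convex polyhedron that carries such an operator is therefore simple, so the restriction to regular polyhedra in [EM] is forced.

A solution of the *martingale problem* is a continuous $K$-valued process $X$ for which $f(X_t)-\int_0^tLf(X_s)\,ds$ is a martingale for all $f\in C_c^\infty$. By (M), solutions exist from every point if $K$ is compact, or under the usual non-explosion conditions [EK, Theorem 4.5.4], [ABI].

In local coordinates set
$$|v|_{z,t}^2=v\cdot\big(t\,a(z)+t^2I\big)^{-1}v .$$

**Theorem 1.2.** *Let $L$ be simply degenerate on $K$, and suppose that the martingale problem has a solution from every point. The following are equivalent.*

1. *$L$ satisfies (H).*
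2. *The martingale problem is well posed. For every bounded Borel function $f$, the function $P_tf(z)=\mathbb E_zf(X_t)$ is smooth on $(0,\infty)\times K$, up to the boundary. For $0<t\le1$, locally uniformly in $z$,*
$$\big|\partial_t^jD^mP_tf(z)[v_1,\dots,v_m]\big|\le C_{j,m}\,t^{-j}\,|v_1|_{z,t}\cdots|v_m|_{z,t}\,\|f\|_\infty. \tag{1.1}$$
3. *For some choice of solutions, the laws of $X_t$ satisfy $\|P_t(z,\cdot)-P_t(z',\cdot)\|_{TV}\le C|z-z'|/t$ for $0<t\le 1$, locally uniformly in $z,z'$.*

In particular, $m$ derivatives cost at most $t^{-m}$. The solution $e^{-x/t}$ of $u_t=xu_{xx}$ shows that this is optimal.

**Corollary 1.3.** *Let $K$ be compact, and let $L$ be simply degenerate with (H). The closure $\overline L$ of $(L,C^\infty(K))$ generates a compact analytic Markov semigroup on $C^0(K)$. For $\lambda>0$, the operator $\lambda-L$ is a bijection of $C^\infty(K)$. If $f$ is Hölder continuous and $u=(\lambda-\overline L)^{-1}f$, then $Du$ and $a^{1/2}D^2u\,a^{1/2}$ are continuous on $K$.*

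### 1.4. Applications

Condition (H) holds, for every drift allowed by (M), if $N_p=J_p$ for all $p$. This covers the generalized Kimura diffusions of [EM].

It also covers Wishart operators with state-dependent coefficients on $r\times r$ semidefinite matrices $X$:
$$a(X)(\xi,\xi)=2\operatorname{tr}\big(X\xi\,\Sigma(X)\,\xi\big),\qquad b(X)\ge(r-1)\Sigma(X).$$
Here $\Sigma>0$ and $b$ are arbitrary smooth matrix functions. Equality in the drift condition may hold on any set.

Call $L$ *strict* if $L=L'+V$, where $L'$ satisfies (M) and the vector field $V$ can be used in (S) at every point. Strict operators satisfy (H), because $L\Gamma(f)(p)\ge\langle\xi\circ\xi,V\rangle>0$ when $0\neq\xi=df(p)\in N_p$. For a Heston operator on $\{x\ge0\}$, condition (H) is exactly $b^x>0$ on the boundary.

The operator $\partial_y^2+(x+y^2)\partial_w^2+x\partial_x^2$ belongs to none of these classes, and it also satisfies (H).

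We assume smooth coefficients throughout, so the results of [BP, P] for Hölder coefficients are not superseded. When (H) fails we make no claim about uniqueness, or about smoothing at a slower rate.

### 1.5. Outline of Text

Part I proves Theorem 1.1, apart from an algebraic proposition deferred to the Appendix. Part II constructs the model operators and proves two Liouville theorems. Part III proves regularity by induction on $\dim J_p$, and then Theorem 1.2.

### 1.6. Notational Conventions

The letters $C$ and $c$ denote positive constants. "Smooth on $K$" means that all derivatives extend continuously from the interior. Since $K$ turns out to be a Lipschitz domain, such functions extend smoothly across $\partial K$. Inequalities between elements of $J_p$ refer to the cone $\Pi_p$.

# Part I. Geometry and the Maximum Principle

## 2. Consequences of the Maximum Principle

Throughout Part I, $L$ is simply degenerate on $K$.

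### 2.1. The Tangent Cone

**Lemma 2.1.** *Let $p\in K$.*

(a) *We have $a(p)\ge0$. If $\varphi\ge0$ on $K$ near $p$ and $\varphi(p)=0$, then $d\varphi(p)\in N_p$. In particular $J_p\subset N_p$.*

(b) *For every smooth $1$-form $\omega$, the local flow of the vector field $a\omega$ preserves $K$.*

(c) *Near $p$, the set $K$ equals $\{a\ge0\}$, a Lipschitz domain with interior $\{a>0\}$.*

(d) *The cone $\Pi_p$ is closed and pointed, and the tangent cone $\mathcal T_p$ of $K$ is its dual. A curve leaving $p$ with velocity $v\in\operatorname{int}\mathcal T_p$ initially lies in $K$. For such $v$, and for $z\in K$ near $p$,*
$$\langle\xi\circ\xi,v\rangle\ge c|\xi|^2\quad(\xi\in N_z),\qquad \langle\nu,v\rangle\ge c|\nu|\quad(\nu\in\Pi_z). \tag{2.1}$$
*Limits of elements of $\Pi_z$, as $z\to p$, lie in $\Pi_p$.*

*Proof.* (a) Applying (M) to $-\langle\xi,z-p\rangle^2$ gives $a(p)\ge0$. For every $\Lambda$, the function $\varphi-\Lambda\varphi^2$ has a local minimum on $K$ at $p$. Hence $L\varphi(p)\ge2\Lambda\Gamma(\varphi)(p)$, which forces $\Gamma(\varphi)(p)=0$. Taking $\varphi=a(\xi,\xi)$ gives $\xi\circ\xi\in N_p$.

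(b) By (a), $a\omega$ is orthogonal to the normal of any ball touching $K$ from outside. Bony's theorem [Bo] states that a Lipschitz vector field with this property preserves $K$.

(c) By (S), we have $\partial_va+Ca\ge cI$ near $p$, for an open set of vectors $v$. Thus $e^{Cs}a(z+sv)$ is strictly increasing in $s$. If $N_p\ne0$, it follows that $\{a\ge0\}$ is locally the region above a Lipschitz graph, with connected interior $\{a>0\}$.

Points touched by exterior balls are dense in $\partial K$. So (a) shows that $\partial K$ does not meet $\{a>0\}$. Since $K\subset\{a\ge0\}$ and $K$ has interior points near $p$, the two sets agree.

(d) The elements of $\Pi_z$ are the covectors $\nu=d\operatorname{tr}(a\Xi)(z)$, with $\Xi\ge0$ a constant matrix whose range lies in $N_z$. For $v$ as in (S) we have $\langle\nu,v\rangle\ge c\operatorname{tr}\Xi$. This gives (2.1) and the assertions about $\Pi_p$.

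The vectors in (S) form the interior of the dual cone. For them $a(p+sv+o(s))>0$ when $s>0$ is small. Conversely, every tangent vector to $K$ is non-negative on $\Pi_p$. ∎

**Proposition 2.2.** *$(J_p,\circ)$ is a Euclidean Jordan algebra, and $\Pi_p$ is its cone of squares.*

The proof is in the Appendix. We use three standard facts about these algebras [FK, Chapters III–IV].

* Every element is a linear combination of orthogonal idempotents.
* Multiplication by an idempotent is diagonalizable, with eigenvalues in $\{0,\frac12,1\}$.
* If $\chi$ is idempotent and $-C\chi\le j\le C\chi$, then $\chi\circ j=j$ and $j\circ j\le C^2\chi$.

### 2.2. Second Order Identities

Fix $z\in K$. Give $R=\operatorname{range}a(z)$ the inner product $\langle a\xi,a\eta\rangle=a(\xi,\eta)$. Choose vector fields $X_i=a\xi_i$, $i\le m$, that form an orthonormal basis of $R$ at $z$. Let $\sigma$ run over a transversal to $R$ through $z$, and use the coordinates
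$$(s,\sigma)\mapsto\exp\Big(\sum s_iX_i\Big)(\sigma).$$
By Lemma 2.1(b), $K=\mathbb R^m\times K'$ near $z$. Let $Z\subset K$ be the slice through $z$ on which $\sigma$ is constant.

If $df(z)\in N_z$, then $z$ is a critical point of $f|_Z$. Let $H_f$ be the Hessian of $f|_Z$, viewed as a symmetric operator on $R$. Call $\xi\in N_z$ *flat* if $\xi=df(z)$ for some $f$ with $\Gamma(f)=O(|s|^3)$ on $Z$.

**Lemma 2.3.**

(a) *There is a linear functional $\beta$ on $N_z$, non-negative on $\Pi_z$, such that*
$$Lf(z)=\operatorname{tr}H_f+\beta(df(z))\qquad\text{whenever } df(z)\in N_z.$$

(b) *The flat covectors form a subspace containing $J_z$. If $dg(z)$ and $dh(z)$ are flat, then*
$$\partial_v(a\,dg)=H_gv\quad(v\in R),\qquad H_{\Gamma(g,h)}=H_gH_h+H_hH_g.$$

(c) *If $\Gamma(f)(z)=L\Gamma(f)(z)=0$, then $\xi=df(z)$ is flat and $\beta(\xi\circ\xi)=0$.*

*Proof.* (a) At $z$ the second order part of $L$ is $\Delta_s$, and $N_z$ is spanned by the $d\sigma_i$. Let $\beta$ be the $\sigma$-component of the drift at $z$.

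Because $K$ is a product, each $\nu\in\Pi_z$ is the differential of a function $\varphi(\sigma)$ that is non-negative on $K$ and vanishes on $Z$. Then (M) gives $\beta(\nu)\ge0$.

(b) By Lemma 2.1(a), such a $\varphi$ has $\Gamma(\varphi)=0$ on $Z$, so $\nu$ is flat. Flat covectors form a subspace by the Cauchy–Schwarz inequality.

Suppose $\Gamma(f)=O(|s|^3)$ on $Z$. Since $|a\,df|^2\le C\Gamma(f)$ and $a\,df$ is smooth, $a\,df=O(|s|^2)$ on $Z$. Hence $X_if=O(|s|^2)$ there, and $H_f=0$.

Write $g=f+g_0$ with such an $f$ and with $dg_0(z)=0$. On $Z$ we get
$$a\,dg=H_gs+O(|s|^2),\qquad \Gamma(g)=|H_gs|^2+O(|s|^3).$$
Now polarize.

(c) By (a), $0=\operatorname{tr}H_{\Gamma(f)}+\beta(\xi\circ\xi)$. Since $H_{\Gamma(f)}\ge0$ and $\beta(\xi\circ\xi)\ge0$, both vanish. ∎

## 3. The Normal Form

*Proof of Theorem 1.1.* We may assume $d>0$. Choose linear coordinates $(y,x)$ centered at $p$ with $J_p$ spanned by the $dx_i$. Let $e$ be the unit of $J_p$. We first construct the stratum through $p$, and then a vector field that dilates $K$ about it.

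*Step 1: idempotents near $e$ are unique.* Consider pairs $(z,\xi)$ near $(p,e)$ with
$$z\in K,\qquad \xi\in N_z,\qquad \xi\circ\xi=\xi. \tag{3.1}$$
Let $G$ be a complement of $N_p$, and let $\operatorname{pr}$ be the projection onto $N_p$ along $G$. Such pairs satisfy the $n+d$ equations
$$a(z)(\xi,\eta)=0\quad(\eta\in J_p\oplus G),\qquad \operatorname{pr}\big(da(z)(\xi,\xi)-\xi\big)=0 .$$

We check that their linearization in $(x,\xi)$ at $(p,e)$ is injective. The equations with $\eta\in J_p$ give $\langle e\circ\eta,\dot x\rangle=0$, so $\dot x=0$. Those with $\eta\in G$ then give $\dot\xi\in N_p$. The remaining ones give $2e\circ\dot\xi=\dot\xi$. Thus $\dot\xi\in J_p$, and so $\dot\xi=0$.

By the implicit function theorem, for each small $y$ the equations have exactly one solution $(x,\xi)$ near $(0,e)$, and it depends smoothly on $y$.

*Step 2: this solution satisfies (3.1).* Since $e$ is interior to $\Pi_p$, we have $\langle e,x\rangle\ge c|x|$ on $K\cap\{y=0,\ |x|\le\delta\}$ for some $\delta>0$. Fix $v\in\operatorname{int}\mathcal T_p$ with zero $y$-component.

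For small $y$, minimize $\langle e,x\rangle$ over the points $(y,x)\in K$ with $|x|\le\delta$. As $p+sv$ is interior to $K$ for small $s>0$, a minimizer $z$ exists and $z\to p$ as $y\to0$.

By Lemma 2.1(d), $e$ is non-negative on those vectors of $\mathcal T_z$ that have zero $y$-component. The set of $dx$-components of elements of $\Pi_z$ is a closed cone, by (2.1). By duality, some $\nu\in\Pi_z$ has $dx$-component $e$. By Lemma 2.1(d) again, $\nu$ stays bounded and its limit points lie in $J_p$. Hence $\nu\to e$, and $\nu\circ\nu-\nu\to0$.

Write $\nu=\sum\lambda_i\chi_i$ with orthogonal idempotents $\chi_i\in J_z$. By (2.1), $c\le|\chi_i|\le C$. Multiplying $\nu\circ\nu-\nu$ by $\chi_i$ shows that $\lambda_i^2-\lambda_i\to0$. So $e_z=\sum_{\lambda_i>1/2}\chi_i$ is an idempotent that tends to $e$.

By Step 1, these points $z=z(y)$ form a smooth $k$-dimensional manifold $S\subset K$, and $e_z$ is smooth along $S$. Since $S\subset K$, the space $J_z$ is contained in the conormal space of $S$ at $z$. At $p$ the two are equal.

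*Step 3: an Euler-like vector field.* Put
$$\rho(y,x)=\langle e_{z(y)},(y,x)-z(y)\rangle .$$
On $S$ we have $\rho=0$ and $d\rho=e_z$, so $V=a\,d\rho$ vanishes on $S$. Let $B_z$ be its linearization at $z\in S$. It annihilates $T_zS$, and its transpose acts on $N_z$ as multiplication by $e_z$. In particular $B_p$ is a projection of rank $d$ with kernel $J_p^\perp$. Hence $B_z$ has $d$ eigenvalues close to $1$.

By Lemma 2.3(b), $B_z$ acts on $R=\operatorname{range}a(z)$ as $H_\rho$. We claim that none of those $d$ eigenvalues occurs on $R$ when $z$ is close to $p$.

Otherwise there are $z\to p$, $\mu\to1$ and unit vectors $u$ of $R$ with $H_\rho u=\mu u$. The Euclidean length $|u|$ is bounded. For $\eta\in J_p$,
$$|\langle\eta,u\rangle|^2\le a(z)(\eta,\eta)\to0 .$$
So $B_pu\to0$. As $\mu u=B_zu$, this gives $|u|\to0$.

On the other hand, $\Gamma(\rho)-\rho$ vanishes at $z$ together with its differential. Lemma 2.3(b) gives
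$$2\mu^2-\mu=D^2\big(\Gamma(\rho)-\rho\big)(z)[u,u]=O(|u|^2),$$
which is a contradiction.

Multiplication by $e_z$ on $N_z=R^\perp$ therefore has $d$ eigenvalues close to $1$. Its range lies in $J_z$. Hence $J_z$ is the whole conormal space of $S$, and $e_z$ is its unit. Thus $B_z$ induces the identity on the normal space of $S$.

*Step 4: linearization.* Suppose a vector field vanishes on a submanifold and induces the identity on its normal bundle. Then it equals the Euler field in a suitable tubular neighborhood [BLM, §2].

Take this neighborhood for $V$. The flow of $V$ preserves $K$, so each fiber of $K$ is a closed cone near the zero section. By Lemma 2.1(d), the fiber over $z$ is the cone in $J_z^*$ dual to $\Pi_z$.

It remains to trivialize the bundle of algebras $J_z$. Choose a smooth frame that is orthonormal for the trace form. There are only finitely many Euclidean Jordan algebras of dimension $d$ [FK, Chapter V]. The structure constants therefore lie in a finite union of $O(d)$-orbits, and by continuity in a single one.

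An orbit is a compact homogeneous submanifold, so it admits smooth local sections. A smooth change of frame thus makes the structure constants independent of $z$. The fibers of $K$ become one fixed symmetric cone. ∎

# Part II. Analysis of Model Problems

## 4. The Model Operators

In Part II,
$$E=\mathbb R^k\times\mathcal C,\qquad S=\mathbb R^k\times\{0\},$$
with $d>0$. A *compact family* on an open set $\Omega$ is a set $\mathcal F$ of operators that is compact in $C^\infty(\Omega)$, each member being simply degenerate and satisfying (H) on the part of the state space in $\Omega$.

Fix such a family for the state space $E$, and let $q$ range over a compact subset of $S\cap\Omega$. On $S$ we have $a\,dx_i=0$ and $b^x\in\mathcal C$.

For small $h\in S$ both matrices $a(q\pm h)$ are non-negative. Taylor's formula therefore gives the Glaeser inequalities
$$\pm\partial_ha(q)\le a(q)+C|h|^2,\qquad a(q+h)\le2a(q)+C|h|^2. \tag{4.1}$$

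### 4.1. Rescaling

Put
$$A_{q,r}=r\big(a(q)+r^2\big)^{1/2}.$$
This map preserves $E$ and multiplies $x$ by $r^2$. The corresponding ellipsoids play the role of the Fefferman–Phong balls [FeP]. Let $L_{q,r}$ be $r^2$ times the pullback of $L$ under $z\mapsto q+A_{q,r}z$.

A *model* is a limit $M$ of operators $L_{q,r}$ with $r\to0$ and $(L,q)\to(L_0,p)$. We call $r$ *$\Lambda$-separated* if $a(q)$ has no eigenvalue in $[r^2/\Lambda,\Lambda r^2]$.

Diagonalize $a(q)$ by a rotation of $y$. Call its eigenvalues $\lambda_i$, and put $\mu_i=(\lambda_i+r^2)^{1/2}$. Along a subsequence the rotations converge, as do $\mu_i\to\bar\mu_i$ and $r/\mu_i\to\pi_i$. The diagonal matrix $\pi$ has range in $N_p$, and $\pi_i=1$ on the $x$-variables.

Split $y=(y',w)$ according as $\pi_i=0$ or $\pi_i>0$. Give $y'$ weight $1$, and give $w$ and $x$ weight $2$. Call $y_i'$ *fast* if $\bar\mu_i>0$.

**Lemma 4.1.** *On bounded sets, the derivatives of order $j$ of the coefficients of $L_{q,r}$ are $O(r^{\max(j-2,0)})$. The coefficients of a model depend only on $x$ and the fast variables, and have the following form.*

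* *The $y'y'$ block is the identity, the $y'w$ block is linear in $y'$, and the $y'x$ block is zero.*
* *The $ww$ block is a polynomial of weight at most $2$. The $wx$ and $xx$ blocks are linear in $x$.*
* *The part of $a_M(\xi,\xi)$ that involves $x$ is $\langle\pi\xi\circ\pi\xi,x\rangle$, with the product of $L_0$ at $p$.*
* *The drift is the constant $\pi b_0(p)$.*

*If the scales are $\Lambda$-separated with $\Lambda\to\infty$, then $M$ is homogeneous of degree $-2$ under $\delta_\theta(y',w,x)=(\theta y',\theta^2w,\theta^2x)$.*

*Proof.* The rescaled coefficients are $a^{ij}/(\mu_i\mu_j)$ and $(r/\mu_i)b^i$, evaluated at $q+A_{q,r}z$. A derivative $\partial_l$ contributes a factor $r\mu_l$.

This settles the drift and all derivatives of order at least $2$. In the limit, second derivatives of the matrix carry the factor $\pi_i\pi_j\bar\mu_l\bar\mu_{l'}$. First derivatives in $x$ carry the factor $\pi_i\pi_j$. The value of the matrix at the origin tends to $I-\pi^2$.

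By (4.1), for every sufficiently small $s>0$, a first derivative in $y_l$ at the origin is bounded by
$$C\mu_l\,\frac rs\,\frac{(\lambda_i+s^2)^{1/2}(\lambda_j+s^2)^{1/2}}{\mu_i\mu_j}.$$
We make three choices of $s$.

* With $s=r$, the bound is $O(\mu_l)$.
* If $\pi_i=\pi_j=0$, then $s=c\min(\mu_i,\mu_j)$ gives $o(1)$.
* If $\lambda_i,\lambda_j=o(r^2)$, then $s^2=\max(\lambda_i,\lambda_j,r^4)$ gives $o(1)$.

The blocks with an $x$-index vanish on $S$. Finally, for separated scales each $\pi_i$ is $0$ or $1$, and $\pi_i=1$ means $\lambda_i=o(r^2)$. ∎

Let $\mathcal W$ be the space of polynomials of weight at most $2$. For a model, $\Gamma$ maps $\mathcal W\times\mathcal W$ to $\mathcal W$. Moreover $M$ lowers the weight of every polynomial by at least $2$.

### 4.2. Stability of the Hypotheses

The induction in Part III depends on the fact that (H) survives in the limit, although the center $q$ is allowed to move.

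**Lemma 4.2.** *Let $M$ be a model.*

(a) *If $g\in\mathcal W$ and $M\Gamma(g)=0$, then $g$ does not depend on $w$.*

(b) *$M$ is simply degenerate on $E$ and satisfies (H).*

*Consequently, on any fixed ball, the operators $L_{q,r}$ with $r$ small form a compact family together with the models.*

*Proof.* (a) Write the part of $g$ of weight $2$ as $\langle\xi,(w,x)\rangle+\kappa(y')$. The part of $\Gamma(g)$ of weight $2$ is $G(y')+\langle\pi\xi\circ\pi\xi,x\rangle$, with $G$ a non-negative quadratic form. Thus
$$0=M\Gamma(g)=\Delta G+\langle\pi\xi\circ\pi\xi,b_0^x(p)\rangle .$$
Both terms are non-negative, so both vanish, and $G=0$. Where the fast variables vanish, $G=|d\kappa|^2$. So $\kappa$ depends only on the fast variables.

Define
$$f(z)=\langle\pi\xi,z-p\rangle+\kappa\big((z_i-p_i)/\bar\mu_i\big).$$
For the operator $L_0$, the function $\Gamma(f)$ vanishes at $p$ and has differential $\pi\xi\circ\pi\xi$ there. Restrict $\Gamma(f)$ to the fast directions and use the variables $(z_i-p_i)/\bar\mu_i$. By the formulas in the preceding proof, its quadratic Taylor term is $G$.

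Hence $L_0\Gamma(f)(p)=0$. By (H), $\pi\xi\in J_p$, which means that $\xi$ has no $dw$-component.

(b) Condition (M) passes to the limit. If $0\ne\xi\in N_z$, then $\pi\xi\ne0$, because the $y'y'$ block is the identity. So (S) holds with any $v\in\operatorname{int}\mathcal C$. We may therefore apply Part I to $M$ at a point $z\in E$.

Let $\Gamma(f)(z)=M\Gamma(f)(z)=0$, and put $\xi=df(z)$. We shall replace $f$ by an element of $\mathcal W$ and use (a).

By Lemma 2.3(c), $\xi$ is flat and $\beta(\xi\circ\xi)=0$. Let $\chi\in J_z$ be the sum of the spectral idempotents of $\xi\circ\xi$ with positive eigenvalue. Then $\xi\circ\xi\le C\chi$ and $\beta(\chi)=0$.

Put $j=\chi\circ\xi$. Expanding the squares of $\chi\pm\xi$ gives $\pm j\le C\chi$. Hence $\chi\circ j=j$ and $j\circ j\le C\chi$. The covector $\xi'=\xi-j$ is thus flat, and
$$\chi\circ\xi'=0,\qquad \nu:=\xi'\circ\xi'\le C\chi,\qquad\beta(\nu)=0 .$$
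It suffices to show that $\xi'\in J_z$.

Let $g$ be a linear function with differential $\xi'$. The covectors $\chi$ and $\nu$ are inward normals to $E$ at $z$. We identify them with linear functions of $x$, non-negative on $E$ and zero at $z$. In particular $0\le H_\nu\le CH_\chi$.

The polynomial $\Gamma(\chi,g)\in\mathcal W$ vanishes on $S$, so it is linear in $x$. Its differential at $z$ is zero, so it vanishes identically. By Lemma 2.3(b), $H_g$ anticommutes with $H_\chi\ge0$. Hence $H_gH_\chi=0$.

Let $R_0\subset R$ be the subspace annihilated by $dy'$. Since $a_M(\chi,dy')=0$ identically, Lemma 2.3(b) shows that the range of $H_\chi$ lies in $R_0$. The polynomial $\Gamma(g)-\nu\in\mathcal W$ vanishes to second order at $z$, so it is a function of $y'$ alone. Therefore
$$2H_g^2=H_\nu\quad\text{on }R_0 .$$

It follows that $H_\nu$ vanishes on the range of $H_\chi$. It also vanishes on the kernel of $H_\chi$. So $H_\nu=0$, and $H_g$ vanishes on $R_0$.

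We can now subtract from $g$ a quadratic form in $y'-y'(z)$ to achieve $H_g=0$. By Lemma 2.3, the constant $M\Gamma(g)$ equals $2\operatorname{tr}H_g^2+\beta(\nu)=0$. By (a), $\xi'=\eta+\xi_x$, where $\eta$ involves only $dy'$ and $\xi_x$ only $dx$. Writing $z=(y,x)$, we have
$$0=a_M(z)(\xi',\xi')=|\eta|^2+\langle\xi_x\circ\xi_x,x\rangle ,$$
with the product of $J_p$.

Thus $\eta=0$, and every spectral idempotent of $\xi_x$ with nonzero eigenvalue annihilates $x$. These idempotents are normals to $E$ at $z$. So $\xi'\in J_z$. ∎

## 5. Liouville Theorems

An upper semicontinuous function $u$ is a *subsolution* of $(\partial_t-L)u=g$ if $(\partial_t-L)\varphi\le g$ wherever a smooth $\varphi$ touches $u$ from above. Touching is understood relative to $\mathbb R\times K$, with boundary points included. Supersolutions are defined symmetrically.

By (M), classical solutions that are smooth up to the boundary are both. These viscosity inequalities are preserved by locally uniform limits and by half-relaxed limits [CIL, §6].

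### 5.1. The Model Semigroup

Let
$$\varrho=\big(1+|y'|^4+|w|^2+|x|^2\big)^{1/2}.$$
Let $\mathcal X_\alpha$ be the Banach space of continuous $f$ on $E$ with $fe^{-\alpha\varrho}\to0$ at infinity. Polynomials are dense in $\mathcal X_\alpha$. Indeed, a measure annihilating them has an analytic Fourier transform that vanishes to infinite order at $0$.

**Lemma 5.1.** *The martingale problem for a model $M$ has a solution from each $z\in E$, and all solutions have the same law $P_t(z,\cdot)$ at time $t$. Moreover:*

(a) *$P_t=e^{tM}$ on polynomials. For each $T$ there is $\alpha\in(0,1)$ such that $P_te^{\alpha\varrho}\le e^\varrho$ for $t\le T$.*

(b) *A subsolution of $(\partial_t-M)u=0$ on $\mathbb R\times E$ with polynomial growth satisfies $u(t,\cdot)\le P_{t-s}u(s,\cdot)$ for $s<t$.*

*Proof.* Lemma 4.1 gives $\Gamma(\varrho)\le C_0\varrho$ and $|M\varrho|\le C_0$. With $\alpha=e^{-3C_0T}$, the function
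$$W(t,z)=\exp\big(\alpha e^{3C_0t}\varrho\big)$$
is a strict supersolution for $0\le t\le T$.

Together with (M), this gives non-exploding solutions and the exponential bound. The moments obey a nilpotent linear system, so they are given by $e^{tM}$. By the exponential bound they determine the law. This is the usual argument for polynomial diffusions [FL].

For (b), take a continuous $f\ge u(s,\cdot)$ of polynomial growth, and a polynomial $F$ with $|f-F|\le\varepsilon e^{\alpha\varrho}$. The strict supersolution $e^{(t-s)M}F+\varepsilon W(t-s,\cdot)$ dominates $u$ at time $s$ and near spatial infinity. Hence it dominates $u$ for $s\le t<s+T$. Let $\varepsilon\to0$, and then let $f$ decrease to $u(s,\cdot)$. ∎

### 5.2. Solutions of Polynomial Growth

The equicontinuity assumed in the next statement is supplied by Lemma 6.2.

**Proposition 5.2.** *Let $M$ be a homogeneous model. Suppose that locally bounded families of smooth solutions of $(\partial_t-M)u=0$ are equicontinuous. If $v$ is a continuous solution of $(\partial_t-M)v=F$ on $\mathbb R\times E$, with polynomial growth and with $F$ a polynomial, then $v$ is a polynomial.*

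*Proof.* Subtracting the polynomial $\int_0^te^{(t-s)M}F(s)\,ds$, we may assume $F=0$. Take $\alpha$ from Lemma 5.1 with $T=1$, fix $\theta>0$ with $\theta^2<\alpha$, and define
$$\mathcal Kf=(P_{1-\theta^2}f)\circ\delta_\theta .$$
Then $|\mathcal Kf|\le\|f\|\,e^{1+\theta^2\varrho}$. By hypothesis, $\mathcal K$ maps the polynomials in the unit ball of $\mathcal X_\alpha$ to an equicontinuous set. Hence $\mathcal K$ is a compact operator on $\mathcal X_\alpha$.

Put $f_j(z)=v(-\theta^{-2j},\delta_{\theta^{-j}}z)$. Homogeneity and Lemma 5.1(b) give $f_0=\mathcal K^jf_j$. Polynomial growth gives $\|f_j\|\le C\theta^{-Nj}$ for some $N$.

Let $\mathcal R$ be the Riesz projection for the part of the spectrum of $\mathcal K$ in $\{|\lambda|\ge\theta^N\}$. It has finite rank. On its kernel, $\mathcal K$ has spectral radius less than $\theta^N$. Therefore
$$(1-\mathcal R)f_0=\mathcal K^j(1-\mathcal R)f_j\to0,$$
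and so $f_0=\mathcal Rf_0$.

The polynomials of weight at most $m$ form a finite dimensional space invariant under $\mathcal K$, and hence under $\mathcal R$. Since polynomials are dense and $\mathcal R$ has finite rank, the range of $\mathcal R$ consists of polynomials.

Thus $v(-1,\cdot)$ is a polynomial. By translation in time, so is every $v(s,\cdot)$. Finally $v(t,\cdot)=e^{(t-s)M}v(s,\cdot)$ for $s<t$. ∎

### 5.3. The Absorbing Case

**Proposition 5.3.** *Let $M$ be a model with $b^x=0$. Let $v$ be a continuous solution of $(\partial_t-M)v=0$ on $\mathbb R\times E$ with*
$$|v(t,z)|\le C\big(1+|t|^{1/2}+|z|\big)^{1/2},\qquad |v(t,y,x)-v(t,y,0)|\le C|x|^{1/4}.$$
*Then $v$ is constant.*

*Proof.* Let $\rho=\langle e,x\rangle$, with $e$ the unit of $J_p$. On $E$ it is comparable to $|x|$. We have $M\rho=0$ and $\Gamma(\rho)=\rho$. So $\rho(X_t)$ is a non-negative martingale with quadratic variation $2\int_0^t\rho(X_s)\,ds$. It converges, and the limit must be $0$. Hence $S$ is absorbing, and
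$$P_T\big(|x|^{1/4}\big)(z)\to0\quad\text{as }T\to\infty .$$
Since $v(t,\cdot)=P_Tv(t-T,\cdot)$, it suffices to show that $v$ is constant on $\mathbb R\times S$.

Let $y'\in\mathbb R^m$ and $w\in\mathbb R^l$. On $S$ the operator has the form
$$\sum_i\big(\partial_{y_i'}+\ell_i(y')\cdot\partial_w\big)^2+B(y')(\partial_w,\partial_w)+b'\cdot\partial_w .$$
Here the $\ell_i$ are linear, $B\ge0$ has degree at most $2$, and $b'$ is constant.

Take the Fourier transform in $w$. By the Feynman–Kac–Itô formula [S2], $P_T$ becomes $e^{-T\mathcal H_\xi}$, up to a phase, where
$$\mathcal H_\xi=-\big(\nabla+i\,\xi\cdot\ell(y')\big)^2+B(y')(\xi,\xi).$$

For $\xi\ne0$, the constant magnetic field $\operatorname{curl}(\xi\cdot\ell)$ and the Hessian of $B(\xi,\xi)$ cannot both vanish. If they did, we would have $\xi\cdot\ell=-d\kappa$ for a quadratic form $\kappa$. Then $g=\xi\cdot w+\kappa$ would have $\Gamma(g)$ constant on $S$, contradicting Lemma 4.2(a).

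The Landau and harmonic oscillator lower bounds, together with homogeneity in $\xi$, now give $\mathcal H_\xi\ge c|\xi|$.

The kernel of $e^{-T\mathcal H_\xi}$ is dominated by the Euclidean heat kernel. Factoring the semigroup as $L^1\to L^2\to L^2\to L^\infty$ bounds this kernel by $CT^{-m/2}e^{-c|\xi|T}$. By Fourier inversion, for $z\in S$, the measure $P_T(z,\cdot)$ has a density on $S$ whose $w$-gradient is $O(T^{-m/2-l-1})$.

Since $M$ lowers weights, $P_T\varrho^{2j}(z)=O(T^{2j})$ for all $j$. So the region $\varrho>T^{1+\varepsilon}$ contributes $o(1)$ to $P_Tv(t-T,\cdot)(z)$. The rest of $S$ has volume $O(T^{(1+\varepsilon)(m/2+l)})$, and there $v(t-T,\cdot)=O(T^{(1+\varepsilon)/2})$.

If $z,z'\in S$ differ only in $w$, we conclude that
$$|v(t,z)-v(t,z')|\le CT^{-1/2+C\varepsilon}+o(1)\to0 .$$
Thus $v|_S$ is independent of $w$. It is then an entire solution of the heat equation in $y'$ with sublinear growth, so it is constant. ∎

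# Part III. Analysis of Simply Degenerate Diffusions

## 6. Regularity of Solutions

By a *solution* we now mean a locally bounded function, continuous in the interior of $K$, whose upper and lower semicontinuous envelopes are a subsolution and a supersolution. It is *admissible* if it is smooth on $K$, or if $L$ is strict in the sense of §1.4. Admissibility is preserved by rescaling and by subtracting smooth functions.

**Proposition 6.1.** *Let $\mathcal F$ be a compact family on $\Omega$, let $I$ be an open interval, and let $\mathcal G$ be bounded in $C^\infty(I\times\Omega)$. Consider the admissible solutions of*
$$(\partial_t-L)u=g,\qquad L\in\mathcal F,\quad g\in\mathcal G,\quad |u|\le1 .$$
*They are smooth, and they form a bounded subset of $C^\infty(I\times(K\cap\Omega))$.*

### 6.1. The Induction Argument

The statement is local, and we argue by induction on $d=\max\dim J_z$. For $d=0$ it is classical interior regularity.

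For $d>0$, Theorem 1.1 lets us assume $K=E$. Off $S$ we have $\dim J_z<d$. The proposition therefore holds off $S$, both for $\mathcal F$ and, by Lemma 4.2, for the rescaled operators.

It suffices to argue under the additional assumption:

* **(A)** Either all the solutions considered are smooth, or $b^x\ne0$ on $S$ for every $L\in\mathcal F$.

Indeed, the second alternative, applied to a single strict operator, shows that all admissible solutions are smooth. The first alternative then applies. Note that (A) is inherited by the rescaled families.

Let
$$Q=[-1,1]\times\{(y,x)\in E:\ |y|\le1,\ |x|\le1\}.$$
For $\zeta=(t_0,q)$ in a compact subset of $I\times(S\cap\Omega)$, put
$$\Phi_{\zeta,r}(t,z)=(t_0+r^2t,\ q+A_{q,r}z),\qquad Q_r(\zeta)=\Phi_{\zeta,r}(Q).$$
For $s\ge1$, the eigenvalues of $A_{q,r}^{-1}A_{q,sr}$ lie in $[s,s^2]$. The function $u\circ\Phi_{\zeta,r}$ solves the equation for $L_{q,r}$ with right hand side $r^2g\circ\Phi_{\zeta,r}$.

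### 6.2. The Hölder Estimate

Write $\operatorname{osc}(\zeta,r)$ for the oscillation of $u$ on $Q_r(\zeta)$.

**Lemma 6.2.** *Under (A) there is $\gamma>0$ such that $\operatorname{osc}(\zeta,r)\le Cr^\gamma$. In particular the solutions are equicontinuous at every point.*

*Proof.* By compactness, it is enough to treat $L$ near a given $L_0$ and $\zeta$ near a given $\zeta_0=(t_0,p)$. Fix a metric on $\mathcal F$.

*Case 1: $b_0^x(p)\ne0$.* We claim that for some $\Lambda>1$,
$$\operatorname{osc}(\zeta,r/\Lambda)\le(1-\Lambda^{-1})\operatorname{osc}(\zeta,\Lambda r)+\Lambda r^2$$
whenever $r\le\Lambda^{-2}$ and $(L,\zeta)$ is within $1/\Lambda$ of $(L_0,\zeta_0)$. Iterating this proves the estimate.

Suppose the claim fails along a sequence $\Lambda\to\infty$. Normalize $u\circ\Phi_{\zeta,r}$ so that its infimum and supremum on $\Phi_{\zeta,r}^{-1}Q_{\Lambda r}(\zeta)$ are $0$ and $1$. These sets exhaust $\mathbb R\times E$. The right hand sides tend to zero in $C^\infty$, since $\operatorname{osc}(\zeta,\Lambda r)\ge\Lambda r^2$. Along a subsequence the operators tend to a model $M$.

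Let $\overline v$ and $\underline v$ be the upper and lower half-relaxed limits. Failure of the claim gives $\overline v(0,0)-\underline v(0,0)=1$. By the induction hypothesis we may choose the subsequence so that $\overline v=\underline v$ off $S$. Lemma 5.1(b) then gives
$$1\le\int(\overline v-\underline v)(-1,z)\,P_1(0,dz)\le P_1(0,S).$$
This is impossible, since $\int x\,P_1(0,dz)=b_0^x(p)\ne0$.

*Case 2: $b_0^x(p)=0$.* By (A) the solutions are smooth. For $\zeta=(t,q)$ let
$$\sigma(\zeta)=\eta-|t-t_0|^{1/2}-|q-p|,$$
and put
$$\Theta=\sup_{\zeta,\ 0<r\le\sigma(\zeta)}\big(\sigma(\zeta)/r\big)^{1/2}\operatorname{osc}(\zeta,r)<\infty .$$
We claim that for some small $\eta$ we have $\Theta\le1/\eta$ whenever $L$ is within $\eta$ of $L_0$.

Suppose this fails along a sequence $\eta\to0$. Choose $(\zeta,r)$ attaining at least half of the supremum. Then $\sigma(\zeta)/r\to\infty$ and $r^2/\operatorname{osc}(\zeta,r)\to0$. Set
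$$v=\frac{u\circ\Phi_{\zeta,r}-u(\zeta)}{\operatorname{osc}(\zeta,r)} .$$

Let $\zeta'=\Phi_{\zeta,r}(\tilde\zeta)$, with $\tilde\zeta$ in a bounded subset of $\mathbb R\times S$. Then $\sigma(\zeta')/\sigma(\zeta)\to1$. So eventually, uniformly for bounded $s$,
$$\operatorname{osc}(\zeta',sr)\le3s^{1/2}\operatorname{osc}(\zeta,r). \tag{6.1}$$

By (4.1), for $s\le1$ the set $\Phi_{\zeta,r}^{-1}Q_{sr}(\zeta')$ contains the relative ball of radius $cs^2$ about $\tilde\zeta$. Thus the functions $v$ are locally bounded, and equicontinuous at points of $S$. Off $S$ they are equicontinuous by induction.

A subsequence converges to a solution for a model with $b^x=0$, and the limit has oscillation $1$ on $Q$. By (6.1) it satisfies both bounds in Proposition 5.3. So it is constant, a contradiction. ∎

### 6.3. Higher Order Regularity

Fix $N$. Let $\mathcal P$ be the space of polynomials in $(t,z)$ of ordinary degree at most $N$. Let $\omega(r)$ be the uniform distance on $Q_r(\zeta)$ from $u$ to $\mathcal P$, attained at $F_r\in\mathcal P$. Put
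$$u_r=(u-F_r)\circ\Phi_{\zeta,r},\qquad h_r=r^2g\circ\Phi_{\zeta,r}-(\partial_t-L_{q,r})(F_r\circ\Phi_{\zeta,r}),$$
so that $(\partial_t-L_{q,r})u_r=h_r$.

**Lemma 6.3.** *In $C^\infty$ on bounded sets, $h_r=G_r+O(r^{N+1})$, where $G_r$ is a polynomial of degree at most $2N+2$ with $\|G_r\|\le C(\omega(r)+r^{N+1})$.*

*Proof.* The polynomial $F_r\circ\Phi_{\zeta,r}$ is bounded by $2$ on $Q$, so its coefficients are bounded. Replace $r^2g\circ\Phi_{\zeta,r}$ and the coefficients of $L_{q,r}$ by their Taylor polynomials of degree $N+2$. By Lemma 4.1 the error is $O(r^{N+1})$. This defines $G_r$.

There is a ball of radius $c$ in the interior of $Q$ on which, up to a change of sign, $G_r\ge c\|G_r\|$. On it $u_r$ is smooth and $|u_r|\le\omega(r)$. Adding a paraboloid of size $C\omega(r)$ to $u_r$ produces an interior minimum. At that point $h_r\le C\omega(r)$. ∎

**Lemma 6.4.** *Under (A), $\omega(r)\le Cr^N$.*

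*Proof.* Fix a small $r_0$, and put $r_j=2^{-j}r_0$ and $m_j=r_j^{-N}\omega(r_j)$. Always $m_j\le2^Nm_{j-1}$.

We claim that for some $\Lambda$, no $\Lambda$-separated scale $r_j$ satisfies
$$m_j\ge\max(\Lambda,m_0,\dots,m_{j-1}). \tag{6.2}$$
At most $n(1+\log_2\Lambda)$ of the $r_j$ fail to be $\Lambda$-separated. So the claim bounds the $m_j$ uniformly, which proves the lemma.

Suppose that (6.2) holds at $\Lambda$-separated scales along a sequence $\Lambda\to\infty$. Then $r=r_j\to0$, and along a subsequence $L_{q,r}$ tends to a homogeneous model $M$. Let $v=u_r/\omega(r)$.

Write $2^iQ$ for the ordinary dilate of $Q$. It is contained in $\Phi_{\zeta,r}^{-1}Q_{2^ir}(\zeta)$, so (6.2) gives
$$\operatorname{dist}_Q(v,\mathcal P)=1,\qquad \operatorname{dist}_{2^iQ}(v,\mathcal P)\le2^{iN}\quad(i\le j). \tag{6.3}$$
Since $|v|\le1$ on $Q$, the best approximation on $2^iQ$ is bounded by $1+2^{iN}$ on $Q$. Hence $|v|\le C2^{2iN}$ on $2^iQ$.

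By Lemma 6.3, the right hand sides are bounded in $C^\infty$ and tend, along a subsequence, to a polynomial. By Lemma 6.2 for the rescaled family, a further subsequence of the $v$ converges locally uniformly.

Lemma 6.2 for the single operator $M$ supplies the hypothesis of Proposition 5.2. So the limit is a polynomial. The second relation in (6.3) shows that its degree is at most $N$, and this contradicts the first. ∎

*Completion of the proof of Proposition 6.1.* Take a point $(t,y,x)$ with $x\ne0$ small. Put $\zeta=(t,y,0)$ and $r^2=2|x|$. In the chart $\Phi_{\zeta,r}$, this point lies in a fixed compact set disjoint from $S$.

By Lemmas 6.3 and 6.4, the functions $r^{-N}u_r$ are bounded on $Q$, and their right hand sides are bounded in $C^\infty$. By induction their derivatives are bounded at this point. Hence, for space-time derivatives of order $m$,
$$|D^m(u-F_r)(t,y,x)|\le Cr^{N-2m}.$$
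By the equivalence of norms on $\mathcal P$, we also have $|D^m(F_s-F_{2s})|\le Cs^{N-2m}$ on $Q_s(\zeta)$.

Choose $N>2m$ and sum over $s=r,2r,4r,\dots$ up to a fixed scale. This bounds $D^mu$ off $S$, uniformly. As $u$ is continuous and $E$ is convex, $u$ is smooth up to $S$, with uniform bounds. ∎

### 6.4. Short Time Estimates

**Proposition 6.5.** *Let $\mathcal F$ be a compact family on $\Omega$, and let $0<\tau\le1$. Let $u$ be a smooth solution of $(\partial_t-L)u=0$ on $(t-\tau,t+\tau)\times(K\cap\Omega)$, with $L\in\mathcal F$ and $|u|\le1$. Then, locally uniformly in $z$,*
$$\big|\partial_t^jD^mu(t,z)[v_1,\dots,v_m]\big|\le C\tau^{-j}\prod_i|v_i|_{z,\tau}.$$

*Proof.* We have $c\tau^{-1/2}|v|\le|v|_{z,\tau}\le\tau^{-1}|v|$. By the chain rule, the assertion is therefore independent of the coordinates. We may also assume that $\tau$ is small.

We argue by induction on $d$, the case $d=0$ being classical. Let $z=(y,x)$ be near $S$. Rescale about $q=(y,0)$ with $r^2=\max(2|x|,\tau)$, and write $A=A_{q,r}$.

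The point $z$ becomes $\tilde z=(0,x/r^2)$, and $\tau$ becomes $\tilde\tau=\tau/r^2$. If $\tilde\tau=1$, Proposition 6.1 gives the estimate for the rescaled solution. Otherwise $\tilde z$ is at distance $\frac12$ from $S$, and the induction hypothesis gives it.

The rescaled matrix is $\tilde a=r^2A^{-1}aA^{-1}$, and $A\ge r^2$. So
$$A\big(\tilde\tau\tilde a+\tilde\tau^2\big)A\ge\tau a+\tau^2 .$$
Thus $|A^{-1}v|_{\tilde z,\tilde\tau}\le|v|_{z,\tau}$, and the estimate scales back. ∎

## 7. Existence of Solutions and the Semigroup

*Proof of Theorem 1.2.* **(1) implies (2).** By (2.1) and a partition of unity, there is a smooth vector field $V$ with $V(z)\in\operatorname{int}\mathcal T_z$ on $K$. The operators $L_\varepsilon=L+\varepsilon V$, $0\le\varepsilon\le1$, form a compact family, and they are strict for $\varepsilon>0$.

Let $f\in C_c^\infty$ with $|f|\le1$, and let $C_f$ bound $|L_\varepsilon f|$ for all $\varepsilon$. On $(0,\infty)\times K$, the functions
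$$\max(f-C_ft,-1)\qquad\text{and}\qquad\min(f+C_ft,1)$$
are a subsolution and a supersolution for $L_\varepsilon$. Let $u_\varepsilon$ be the largest subsolution between them.

Perron's argument [CIL, §4] shows that the lower envelope of $u_\varepsilon$ is a supersolution. The argument applies at boundary points too, because by (M) a smooth classical subsolution is a subsolution there. On each small interior cylinder, maximality forces $u_\varepsilon$ to equal its caloric replacement. So $u_\varepsilon$ is smooth in the interior, and it is an admissible solution.

By Proposition 6.1, the $u_\varepsilon$ are bounded in $C^\infty((0,\infty)\times K)$. A subsequence converges, as $\varepsilon\to0$, to a smooth solution $u$ of $u_t=Lu$ with $|u|\le1$ and $|u-f|\le C_ft$.

For any solution $X$ of the martingale problem, $u(t-s,X_s)$ is a bounded local martingale. Hence
$$\mathbb Ef(X_t)=\mathbb Eu(t,X_0).$$
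The one-dimensional distributions are thus determined by the initial law. This implies uniqueness [EK, Theorem 4.4.2].

Proposition 6.5 with $\tau=t$ gives (1.1) for these $f$. By the Arzelà–Ascoli theorem, the set of $f$ with $|f|\le1$ for which $P_tf$ is a smooth solution obeying these bounds is closed under pointwise limits. It therefore contains every Borel $f$ with $|f|\le1$.

**(2) implies (3).** This holds because $|v|_{z,t}\le|v|/t$ and $K$ is a Lipschitz domain.

**(3) implies (1).** Suppose that $f\in C_c^\infty$ has $\Gamma(f)(p)=L\Gamma(f)(p)=0$ but $df(p)\notin J_p$. By Theorem 1.1 there is a smooth curve $z(s)$ in the stratum $\{x=0\}$ with $z(0)=p$ and $f(z(s))=f(p)+s$. Since $\Gamma(f)\ge0$ on this curve, $\Gamma(f)(z(s))=O(s^2)$.

Fix $\kappa\ge0$, start $X$ at $z(\kappa t)$, and let $t\to0$. For $s\le t$, Dynkin's formula gives
$$\mathbb E\,\Gamma(f)(X_s)=O(t^2)+\int_0^s\mathbb E\,L\Gamma(f)(X_{s'})\,ds'=o(t).$$
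The martingale part of $f(X_t)$ therefore has variance $o(t^2)$. Consequently
$$\frac{f(X_t)-f(p)}t\longrightarrow\kappa+Lf(p)\quad\text{in probability}.$$

For each $\kappa>0$, the laws started from $p$ and from $z(\kappa t)$ thus become mutually singular as $t\to0$. By (3), their distance is at most $C\kappa$. This is a contradiction for small $\kappa$. ∎

*Proof of Corollary 1.3.* For smooth $f$ we have $P_tf-f=\int_0^tP_sLf\,ds$. So $P_t$ is strongly continuous, and its generator extends $L$. The space $C^\infty(K)$ is dense and invariant, so it is a core. By (1.1), $P_t$ is compact and $\|\partial_tP_t\|\le C/t$, which gives analyticity.

For smooth $f$, the function $\partial_t^{m+1}P_tf=P_tL^{m+1}f$ is $O(t^{-m})$ in $C^m(K)$. Taylor's formula about $t=1$ shows that $P_tf$ stays bounded in $C^m(K)$ as $t\to0$. Hence $\int_0^\infty e^{-\lambda t}P_tf\,dt$ is smooth, and $\lambda-L$ is a bijection of $C^\infty(K)$.

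If $f\in C^\gamma(K)$, then $\|P_tf-f\|_\infty\le Ct^{\gamma/2}$. Apply (1.1) to
$$P_{2t}f-P_{4t}f=P_t(P_tf-P_{3t}f)$$
and sum over dyadic times. Since $|a^{1/2}v|_{z,t}\le t^{-1/2}|v|$, we obtain
$$|DP_tf|+|a^{1/2}D^2P_tf\,a^{1/2}|\le Ct^{\gamma/2-1}\qquad(t\le1).$$
The right hand side is integrable at $0$, which proves the last assertion. ∎

# Appendix. Proof of Proposition 2.2

We use the characteristic function of a cone, as in the proof of the Koecher–Vinberg theorem [FK, Chapters I and III]. Here self-duality is not known in advance.

Write $J=J_p$ and $\Pi=\Pi_p$. For $\xi\in J$, let $R_\xi$ be multiplication by $\xi$ on $J$, and put $\tau(\xi)=\operatorname{tr}R_\xi$. Squares of nonzero elements lie in $\Pi\setminus\{0\}$.

The flow of $a\xi$ fixes $p$ and preserves $K$, so its linearization preserves $\mathcal T_p$. Taking transposes gives
$$e^{sR_\xi}\Pi=\Pi\qquad(s\in\mathbb R).$$

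On $\operatorname{int}\Pi$ let
$$F(\eta)=\log\int_{\Pi^*}e^{-\langle\eta,x\rangle}\,dx .$$
Its Hessian is positive definite, and $-dF$ is a bijection of $\operatorname{int}\Pi$ onto $\operatorname{int}\Pi^*$ [FK, §I.3].

We have $F(e^{sR_\xi}\eta)=F(\eta)-s\tau(\xi)$. Differentiate once in $s$, and then twice in $\eta$:
$$-dF(\eta)[\xi\circ\eta]=\tau(\xi), \tag{A.1}$$
$$d^2F(\eta)[\zeta,\xi\circ\eta]=-dF(\eta)[\xi\circ\zeta], \tag{A.2}$$
$$d^3F(\eta)[\zeta,\theta,\xi\circ\eta]+d^2F(\eta)[\zeta,\xi\circ\theta]+d^2F(\eta)[\theta,\xi\circ\zeta]=0. \tag{A.3}$$

The right hand side of (A.2) is symmetric and positive definite in $(\xi,\zeta)$. So for interior $\eta$, the operator $R_\eta$ is self-adjoint and positive with respect to $d^2F(\eta)$. By continuity, $R_\xi$ has non-negative spectrum for every $\xi\in\Pi$.

*The trace is strictly positive on $\Pi\setminus\{0\}$.* Let $\Pi_0=\Pi\cap\ker\tau$. For $\xi\in\Pi_0$, the function $\tau(e^{sR_\xi}\xi)$ is non-negative and vanishes at $s=0$. Hence $\xi\circ\xi\in\Pi_0$.

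Suppose $\Pi_0\neq\{0\}$. Brouwer's theorem, applied to normalized squaring on a compact base of $\Pi_0$, gives a nonzero idempotent $\chi\in\Pi_0$. Then $1$ is an eigenvalue of $R_\chi$, so $\tau(\chi)\ge1$. This is a contradiction.

*There is a unit.* We may now choose $e\in\operatorname{int}\Pi$ with $-dF(e)=\tau$. Let $B=d^2F(e)$. By homogeneity,
$$B(\zeta,e)=\tau(\zeta),\qquad d^3F(e)[\zeta,\theta,e]=-2B(\zeta,\theta).$$
By (A.2) and (A.1),
$$B(\zeta,e\circ e)=\tau(e\circ\zeta)=\tau(\zeta)=B(\zeta,e),$$
so $e\circ e=e$. Taking $\xi=\eta=e$ in (A.3), and using that $R_e$ is self-adjoint, gives $R_e=I$.

*The form $B$ is associative.* At $\eta=e$, equation (A.3) says that any two of the three numbers
$$B(\xi\circ\zeta,\theta),\qquad B(\xi\circ\theta,\zeta),\qquad B(\zeta\circ\theta,\xi)$$
have sum $-d^3F(e)[\xi,\zeta,\theta]$. Each therefore equals $-\frac12d^3F(e)[\xi,\zeta,\theta]$. In particular every $R_\xi$ is self-adjoint for $B$.

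*The Jordan identity holds.* The commutator $D=[R_\xi,R_\zeta]$ lies in the Lie algebra of the automorphism group of $\Pi$. It has trace zero and annihilates $e$. So $e^{sD}$ preserves $F$ and fixes $e$. It then preserves $B$ and $d^3F(e)$, and hence the product. Thus $D$ is a derivation.

Read as a function of $\zeta$, the identity $D(\xi^2)=2\xi\circ D\xi$ becomes
$$3R_\xi R_{\xi^2}=R_{\xi^3}+2R_\xi^3 .$$
The right hand side is self-adjoint, so $R_\xi$ commutes with $R_{\xi^2}$. Hence $J$ is a Euclidean Jordan algebra.

*The cone is the cone of squares.* Consider the group generated by the $e^{R_\xi}$. Its orbits in $\operatorname{int}\Pi$ are open, because $R_\eta$ is invertible there. So $\operatorname{int}\Pi$ is the orbit of $e$. This group preserves the cone of squares [FK, Chapter III], which therefore contains $\Pi$. The reverse inclusion holds by definition. ∎
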